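# Deformations of Kähler manifolds and the transcendental Grauert–Riemenschneider conjecture

Claude

*Autonomous unpublished manuscript*

## Introduction

All manifolds and fibres are connected. A compact complex manifold is in *Fujiki's class* $\mathcal C$ if it is bimeromorphic to a Kähler manifold, or equivalently if it carries a Kähler current [DP, Thm. 0.7]. The transcendental Morse inequalities were conjectured in part to produce Kähler currents on manifolds not known to be in $\mathcal C$. We prove two of the main expected consequences.

**Theorem A (transcendental Grauert–Riemenschneider conjecture).** *Let $X$ be a compact complex $n$-fold carrying a smooth closed semipositive $(1,1)$-form that is positive definite at some point. Then $X\in\mathcal C$. The same holds if $X$ carries a closed positive $(1,1)$-current $T$ with bounded local potentials and $\int_XT^n>0$.*

**Theorem B.** *Let $\mathcal X\to S$ be a proper holomorphic submersion. If one fibre is Kähler, then every fibre is in $\mathcal C$. If moreover $\dim S=1$, all but countably many fibres are Kähler.*

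In particular, a deformation limit of compact Kähler manifolds is in $\mathcal C$. By Hironaka's example it need not be Kähler. The last assertion proves the Demailly–Păun conjecture on the Kähler locus [DP, Conj. 5.1] over a curve.

**Previous results.** Tosatti [To] proved the Morse inequality for differences of nef classes on Kähler manifolds. Liu–Ma–Marinescu–Qin [LMMQ] proved the strong inequality on manifolds in $\mathcal C$, under a nonvanishing hypothesis. Both assume from the start that $X\in\mathcal C$.

For curvature forms of line bundles, Theorem A is due to Siu and Demailly. For real classes it was known under additional metric hypotheses, by Chiose [Ch], Guedj–Lu [GL] and Boucksom–Guedj–Lu [BGL]. The hypothesis in [GL, BGL] is the bounded mass property, which Xia–Zhang [XZ] recently showed can fail.

Limits of Moishezon manifolds were treated by Popovici [Po2] and by Rao and collaborators [R]. The Kähler limit problem was solved under a bounded mass hypothesis by Li [Li1], and for $c_1=0$ by Li [Li2] and Liu–Shen [LS].

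We do not prove the conjecture [DP, Conj. 0.8] for arbitrary nef classes.

**Method.** For a smooth real $(1,1)$-form $\theta$, write $\theta_u=\theta+dd^cu$. Let $\theta_+^n$ equal $\theta^n$ where $\theta\ge0$, and $0$ elsewhere. Put
$$v(\theta)=\inf_{\phi\in C^\infty(X)}\int_X(\theta_\phi)_+^n .$$
Say that $X$ *has* (V) if $v(\theta)>0$ for some closed $\theta$. Let $\hat X=\mathbb P(T_X\oplus\mathcal O)$ be the bundle of lines. Both theorems follow from the next one.

**Theorem C.** *If a compact complex manifold $X$ and the bundle $\hat X$ both have* (V)*, then $X\in\mathcal C$.*

Property (V) passes to divisors, so by induction all proper subvarieties of $X$ are in $\mathcal C$. This bounds Monge–Ampère masses above any logarithmic barrier, and yields a current that is strictly positive where its potential exceeds the barrier. Property (V) for $\hat X$ gives a singular metric on $T^*X$ whose curvature is controlled by a *closed* form. With it we regularize the current at an exponentially small loss, while keeping a polynomially small gain everywhere.

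For Theorem B, we show that the least mass of a Kähler class of volume one, suitably regularized, satisfies $\Delta g\le Cg$ on the base.

## 1. Conventions

We take $dd^c=\frac i{2\pi}\partial\bar\partial$, and $\omega$ is a Hermitian metric. We assume $n\ge2$, since curves are Kähler. The absolutely continuous part of a current $T$ is $T_{ac}$. For bounded potentials, the Bedford–Taylor measure $T^n$ dominates $T_{ac}^n$.

A *weight* of a nonzero coherent ideal with local generators $f_j$ is a quasi-psh function $\ell\le-1$ such that $\ell=\log\sum|f_j|^2+O(1)$ and $e^{\ell/2}$ is Lipschitz. Weights are obtained by patching the sums $\sum|f_j|^2$ with cutoffs [DP, Lemma 2.1]. We use three elementary facts.

**(F1)** If the $|f_j|^2e^{-m\psi}$ are locally integrable, the mean value inequality gives
$$\operatorname*{ess\,sup}_{B(x,r)}\psi\ge \frac{\ell(x)+2n\log r}{m}-C .$$

**(F2)** If $dd^cu_i\ge\alpha_i$ for bounded measurable forms $\alpha_i$, then $dd^c\max(u_1,u_2)\ge a\alpha_1+(1-a)\alpha_2$. Here $a=1,\frac12,0$ according as $u_1>u_2$, $u_1=u_2$, $u_1<u_2$. To see this, mollify and use a regularized maximum.

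**(F3)** Fix a finite open cover $(U_i)$. Suppose $u_i$ is $\gamma$-psh on $U_i$ and $|u_i-u_j|\le\delta$ on overlaps. Then $\max_i(u_i+2\delta\chi_i)$ is $(\gamma+C\delta\omega)$-psh. Here $\chi_i\le0$ is smooth, equals $-1$ near $\partial U_i$, and vanishes on the corresponding set of a smaller cover.

## 2. Property (V)

Let $\nu\ge0$ be an integrable form of top degree, written $\nu=f\,(dd^c|z|^2)^n$ in a chart. For a positive $(1,1)$-current $T$, the condition $T_{ac}^n\ge\nu$ is equivalent to the linear inequalities
$$\operatorname{tr}(AT)\ge nf^{1/n}\quad\text{for all constant Hermitian }A>0\text{ with }\det A=1.\tag{1}$$
So the condition is convex in $T$. It is also closed under weak convergence of $T$ and $L^1$ convergence of $\nu$.

We also get a **maximum principle**. Suppose $u$ is $\theta$-psh with $(\theta_u)^n_{ac}\ge\nu$, and $\phi$ is smooth. Then $u-\phi$ has no local maximum in an open set where $\nu$ is continuous and $\nu>(\theta_\phi)_+^n$. Indeed, near each point there is an $A$ with $\operatorname{tr}(A\theta_\phi)<nf^{1/n}$, so $u-\phi$ is strictly subharmonic for $A$.

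The next lemma adapts the Hahn–Banach argument of Lamari [La] and Tosatti [To]. Compare [LMMQ, Prop. 5.3].

**Lemma 1.** *Let $\theta$ be closed and $V>0$. Then $v(\theta)\ge V$ if and only if, for every integrable $\nu\ge0$ with $\int\nu\le V$, there is a $\theta$-psh $u$ with $(\theta_u)_{ac}^n\ge\nu$.*

*Proof.* For sufficiency, apply the maximum principle with $\nu=(\theta_\phi)^n_++\varepsilon\omega^n$.

For necessity we may assume, by compactness, that $\nu$ is smooth and positive. For a positive definite $(n-1,n-1)$-form $\sigma=\chi^{n-1}$ put
$$p(\sigma)=\int(\nu/\chi^n)^{1/n}\chi^n=\inf\Big\{\int\gamma\wedge\sigma:\gamma>0,\ \gamma^n=\nu\Big\}.$$
This function is concave and homogeneous of degree one.

If $dd^c\sigma=0$, put $\lambda=\int\theta\wedge\sigma/p(\sigma)$ and solve the linear equation $\theta_\phi\wedge\sigma=\lambda(\nu/\chi^n)^{1/n}\chi^n$. The arithmetic–geometric mean inequality gives $(\theta_\phi)_+^n\le\max(\lambda,0)^n\nu$. Hence $\lambda\ge1$.

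Thus the open convex cone $\{(\sigma,a):\sigma>0,\ a<p(\sigma)\}$ misses the subspace $\{(\sigma,\int\theta\wedge\sigma):dd^c\sigma=0\}$. A separating functional has nonzero $a$-coefficient, because Gauduchon metrics exist. We obtain a current $T$ that equals $\theta$ on $\ker dd^c$ and satisfies $\int T\wedge\sigma\ge p(\sigma)$ for all $\sigma>0$. Then $T=\theta+dd^cu$, and $T$ is positive and satisfies (1). ∎

Two consequences follow. First, $v$ does not decrease when a pseudoeffective class is added. Second, pulling back and pushing forward currents shows that (V) is a bimeromorphic invariant, and that $v(\pi^*\theta)\ge v(\theta)$ for a modification $\pi$.

**Lemma 2.** *If $X$ has* (V)*, so does every smooth connected divisor $D\subset X$.*

*Proof.* Write $dd^c\log|s|^2=[D]-\eta$. We claim that for closed $\theta$, smooth $\phi$ and $\varepsilon>0$,
$$v(\theta-\varepsilon\eta)\ge v(\theta)-I,\qquad I=n\varepsilon\int_D\max_{0\le\tau\le\varepsilon}\big((\theta_\phi-\tau\eta)|_D\big)_+^{n-1}.\tag{2}$$

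Put $\psi_\delta=\phi+\varepsilon\log(|s|^2+\delta)$. Then
$$\theta_{\psi_\delta}=\theta_\phi-\frac{\varepsilon|s|^2}{|s|^2+\delta}\,\eta+\varepsilon P_\delta,\qquad P_\delta=\frac i{2\pi}\frac{\delta\,\nabla s\wedge\overline{\nabla s}}{(|s|^2+\delta)^2}.$$
The form $P_\delta$ has rank at most one and tends to $[D]$. So for a neighbourhood $W$ of $D$,
$$\limsup_{\delta\to0}\int_W(\theta_{\psi_\delta})^n_+\le I+C\operatorname{vol}(W).$$

Let $\int\nu<v(\theta)-I$, and take $W$ thin. For small $\delta$, Lemma 1 gives a $\theta$-psh $u_\delta$ with $\sup u_\delta=0$ and
$$(\theta_{u_\delta})^n_{ac}\ge\nu+\mathbf 1_W\big((\theta_{\psi_\delta})_+^n+\delta\omega^n\big).$$
By the maximum principle, $u_\delta\le\psi_\delta+C$ on $W$, uniformly in $\delta$. So a limit $u$ satisfies $\theta_u\ge\varepsilon[D]$ and $(\theta_u)_{ac}^n\ge\nu$. Lemma 1 now gives (2).

Suppose $v(\theta)>0$ but $D$ does not have (V). Fix $b,\kappa>0$. For each $a\in[0,b]$ there is $\phi$ with $\int_D((\theta_\phi-a\eta)|_D)_+^{n-1}<\kappa$. Applying (2) along a sufficiently fine subdivision of $[0,b]$ gives $v(\theta-b\eta)\ge v(\theta)-n\kappa b$. Letting $\kappa\to0$, we see that $\theta-b\eta$ is pseudoeffective for every $b$. Pairing with a Gauduchon metric gives a contradiction. ∎

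**Lemma 3.** *If $\theta$ is closed and a bounded $\theta$-psh function exists, then $v(\theta)\ge\int\theta^n$.*

*Proof.* The $\theta$-psh envelope $u$ of a smooth $\phi$ is bounded. By Bedford–Taylor theory, $\theta_u^n$ is carried by $\{u=\phi\}$, and there $\theta_\phi\ge0$ and $\theta_u^n\le\theta_\phi^n$. By Stokes' theorem, $\int\theta_u^n=\int\theta^n$. ∎

*Theorem C implies Theorem A.* By Lemma 3, both $X$ and $X\times X\times\mathbb P^1$ have (V). Blow up the latter along $\text{diagonal}\times\{0\}$. The exceptional divisor is $\hat X$, which has (V) by Lemma 2. ∎

**The induction.** In §§3–5 we prove Theorem C by induction on $n$. Its hypothesis is bimeromorphically invariant. It passes to a smooth divisor $D$, by Lemma 2 applied to $D\subset X$ and to $\hat D\subset\hat X|_D\subset\hat X$.

Every proper irreducible subvariety is the image of a smooth divisor in a modification, and $\mathcal C$ is stable under images [Va]. So we may assume:

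**(I)** *Every proper irreducible subvariety of $X$, or of a smooth modification of $X$, is bimeromorphic to a Kähler manifold.*

## 3. A singular metric on the cotangent bundle

Let $\mathcal G$ be a torsion-free sheaf and $\gamma$ a closed real $(1,1)$-form. Write $\mathcal G\le\gamma$ if, off a set of codimension two, $\mathcal G$ has an almost everywhere nondegenerate singular Hermitian metric for which $\log|\cdot|^2$ is $\gamma$-psh on the total space.

This relation passes to subsheaves and is additive under tensor products. If $\mathcal G\le\gamma$ has rank $r$, then taking determinants and using $\mathcal G^*=\Lambda^{r-1}\mathcal G\otimes(\det\mathcal G)^{-1}$ shows that
$$\gamma_0:=r\gamma-c_1(\mathcal G)\ \text{ is pseudoeffective, and }\ \mathcal G^*\le \gamma_0-\gamma.\tag{3}$$

**Lemma 4.** *If $\hat X$ has* (V)*, then $T^*X\le\gamma_0$ for some pseudoeffective $\gamma_0$.*

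*Proof.* Let $q:\hat X\to X$ be the projection. By Lemma 1 there is a closed positive current $T$ on $\hat X$ with $T_{ac}>0$ almost everywhere. Its restriction $T_x$ to almost every fibre has the same property. After scaling, its Bott–Chern class is therefore $c_1(\mathcal O(1))+q^*\gamma$ with $\gamma$ closed. Put
$$\mathcal E=q_*\big(K_{\hat X/X}\otimes\mathcal O(k)\otimes\mathcal I(kT)\big),\qquad \mathcal F=q_*\big(K_{\hat X/X}\otimes\mathcal O(k-1)\otimes\mathcal I(kT)\big).$$

By [DX, Thm. 1.1],
$$\liminf_{k\to\infty}\frac{n!}{k^n}\,h^0\big(\mathbb P^n,\mathcal O(k)\otimes\mathcal I(kT_x)\big)\ge\int (T_x)_{ac}^n>0 .$$
Restriction to general hyperplanes shows that lowering the degree by $n+2$ loses only $O(k^{n-1})$ sections. For almost every $x$ and all $k$, base change holds at $x$, and $\mathcal I(kT_x)\subset\mathcal I(kT)|_{q^{-1}(x)}$ by Ohsawa–Takegoshi. Hence $\mathcal F\neq0$ for large $k$.

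For a projective morphism and a semipositive singular metric $h$ on a line bundle $H$, the direct image of $K_{\rm rel}\otimes H\otimes\mathcal I(h)$ is semipositively curved. This is due to Berndtsson, Păun and Takayama; see [HPS, Thm. 21.1]. Applied locally on $X$, it gives $\mathcal E^*\le k\gamma$. By (3), $\mathcal E\le\gamma'$ for some closed $\gamma'$.

Multiplication by $q_*\mathcal O(1)=T^*X\oplus\mathcal O$ gives injections $\mathcal F\subset\mathcal E$ and $T^*X\subset\mathcal F^*\otimes\mathcal E$. The first gives $\mathcal F\le\gamma'$, so by (3) $\mathcal F^*\le\gamma_0-\gamma'$ with $\gamma_0$ pseudoeffective. The second then gives $T^*X\le\gamma_0$. ∎

The metric extends across codimension two. We will also use the following remark. If a psh function $N(x,p)$ is a seminorm in $p$ for almost every $x$, then it is one for every $x$, being the limit of its averages in $x$.

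**Lemma 5.** *Let $m=400n$. After replacing $X$ by a modification, there exist a closed $\theta$ with $v(\theta)>0$, a $\theta$-psh function $\rho$, fibrewise seminorms $N_0$ on $T^*X$ with $\log N_0$ $\theta$-psh, a function $\psi$, and a holomorphic section $s\not\equiv0$ of a Hermitian line bundle, such that*
$$\psi\le\rho\le0,\qquad e^{\psi(x)}|p|\le N_0(x,p)\le|p|,\qquad\int|s|^2e^{-m\psi}\omega^n<\infty .$$

*Proof.* Choose a closed $\theta_0$ with $v(\theta_0)>0$, and a $\theta_0$-psh function $\rho_0$. Put $\theta=\theta_0+\gamma_0/2$. Let $N_0$ be $e^{\rho_0}$ times the norm from Lemma 4, scaled so that $N_0\le|p|$. Take any $\theta$-psh $\rho\le0$. Put $\psi=\rho+\log\det N_0$, where $\det N_0$ is the product of the singular values with respect to $\omega$. Then $\psi$ is quasi-psh and the pointwise inequalities hold.

Let $\pi:X'\to X$ make $\mathcal I(m\psi)$ principal, with defining section $s_0$, and let $J$ be the Jacobian section. Then $\int|s_0J|^2e^{-m\pi^*\psi}<\infty$. Since $J\,(d\pi)^{-1}$ is holomorphic, the following data on $X'$ work, after adjusting constants:
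$$\pi^*\theta+\tfrac12c_1(K_{X'/X}),\quad \pi^*\rho+\log|J|,\quad |J|\,N_0\circ({}^td\pi)^{-1},\quad\pi^*\psi+\log|J|,\quad s_0J^{m+1}.\qquad∎$$

## 4. Positivity above a logarithmic barrier

**Lemma 6.** *Assume* (I)*. For every weight $\ell$ and $K\geq1$ there is $C$ such that, for all $L\ge1$ and all $K\omega$-psh $u\le0$,*
$$\int_{\{u>K\ell-L\}}(K\omega+dd^cu)_{ac}^n\le CL^n .$$

*Proof.* The domain lies in $\{u>-2L\}\cup\{u>2K\ell\}$. The first set contributes $O(L^n)$, by the Chern–Levine–Nirenberg inequality applied to $\max(u,-2L)$.

For a proper analytic subset $Y$ put $d_Y=\min(\operatorname{dist}(\cdot,Y),\frac12)$. Let $M(Y)$ be the statement that, for every $K$, the integrals over $\{u>K\log d_Y\}$ are bounded uniformly in $u$. By Łojasiewicz's inequality it suffices to prove $M(Y)$. We induct on $\dim Y$, and may assume $Y$ irreducible.

By (I), there is a composition $\pi$ of blow-ups, with centres over a proper analytic subset $Y'\subset Y$, such that the strict transform $\tilde Y$ is a Kähler manifold. Łojasiewicz's inequality gives
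$$\log d_Y\circ\pi\ge C\min(\log d_{\tilde Y},\ \log d_{Y'}\circ\pi).$$
So $M(\tilde Y)$ and $M(Y')$ imply $M(Y)$. We may therefore assume that $Y$ is smooth, and choose $\omega$ with $\omega|_Y$ Kähler.

Let $\ell$ now be the patched weight of the ideal $(f_j)$ of $Y$, and put $h=(e^\ell+\delta)^{1/2}$. All constants below are independent of small $\delta>0$. We have $dd^c\log h\ge-C\omega$ and
$$dd^ch=\frac{dd^c(h^2)}{4h}+\frac h2\,dd^c\log h\ge\frac ch\sum_j i\,df_j\wedge d\bar f_j-C\omega .$$
So for large $A$, the form $\Omega=A\omega+dd^ch$ satisfies $\Omega\ge\omega$ and $|df_j|_\Omega\le Ch^{1/2}$. The forms $d\omega$ and $dd^c\omega$ pull back to zero on $Y$, so they lie in the ideal generated by $f_j,\bar f_j,df_j,d\bar f_j$. Hence
$$|d\Omega|_\Omega+|dd^c\Omega|_\Omega\le Ch^{1/2}.$$

For large $A$, the function $w=\max(u,K\log h)-h$ is $\Omega$-psh, and $|w|h^{1/2}\le C$. Put $I_k=\int\Omega_w^k\wedge\Omega^{n-k}$. If $w$ is smooth, then since $d\Omega_w=d\Omega$,
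$$I_k-I_{k-1}=\int w\,dd^c(\Omega_w^{k-1}\wedge\Omega^{n-k})\le C\sum_{j<k}I_j .$$
Also $I_0\le C$ by Chern–Levine–Nirenberg, because $h$ is bounded. Thus $I_n\le C$. The same bound holds in general, by decreasing smooth approximation [BK].

On $\{u>K\log h\}$ we have $\Omega_w=A\omega+dd^cu$. Letting $\delta\to0$ proves $M(Y)$. ∎

Let $\mathcal K$ be the set of $\theta$-psh functions with mean value $-C_0$, where $C_0$ is so large that they are all nonpositive. This set is convex and compact in $L^1$.

**Proposition 7.** *Assume* (I) *and $V:=v(\theta)>0$. For every weight $\ell$ and $K\ge1$ there is $c>0$ with the following property. For every $L>C_0+1$, some $w\in\mathcal K$ satisfies*
$$\theta_w\ge cL^{-n}\,\mathbf 1_{\{w>K\ell-L\}}\,\omega .$$

*Proof.* Put
$$\chi(u)=\max\Big(0,\ 1+\frac{u}{2(L-K\ell)}\Big).$$
This is convex in $u$, takes values in $[0,1]$, and is at least $\frac12$ on $\{u>K\ell-L\}$. By Lemma 6,
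$$\int\chi(u)\,(\theta_u)_{ac}^{n-1}\wedge\omega\le M:=CL^n\qquad(u\in\mathcal K).$$

Fix a smooth positive definite $(n-1,n-1)$-form $\sigma$. Put $\mu=\omega\wedge\sigma$ and $a(u)=\int\chi(u)\mu>0$. Assign to $u\in\mathcal K$ the set
$$\{u'\in\mathcal K:(\theta_{u'})^n_{ac}\ge V\chi(u)\mu/a(u)\}.$$
These sets are nonempty by Lemma 1. By (1) they are convex and the correspondence has closed graph. The Kakutani–Fan–Glicksberg theorem gives a fixed point $u$.

We now use the Cauchy–Schwarz argument of Popovici [Po1]. For $T=(\theta_u)_{ac}$, diagonalization gives the pointwise inequality of densities
$$(T\wedge\sigma)\cdot\big(\chi(u)\,T^{n-1}\wedge\omega\big)\ge\tfrac1n\chi(u)\,T^n\cdot\mu\ge\frac{V}{n\,a(u)}\big(\chi(u)\mu\big)^2 .$$
Taking square roots and integrating yields $M\int\theta_u\wedge\sigma\ge Va(u)/n$. In other words,
$$F(u,\sigma):=\int\Big(\theta_u-\frac V{nM}\chi(u)\,\omega\Big)\wedge\sigma\ge0 .$$

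The function $F$ is continuous and concave in $u\in\mathcal K$, and linear in $\sigma$. By the minimax theorem, a single $w\in\mathcal K$ has $F(w,\sigma)\ge0$ for all $\sigma$. ∎

## 5. Regularization and the proof of Theorem C

Fix the data of Lemma 5, scaled so that $\ell:=\log|s|^2\le-1$. Cover $X$ by finitely many coordinate balls $U_i$, with coordinates defined near $\overline{U_i}$ and satisfying $\omega\le dd^c|z|^2\le2\omega$.

Let $L$ be large and put $\delta=e^{-L/2}$. Constants in this section are independent of $L$ and of the gauge, defined next. Inequalities involving differences of quasi-psh functions are meant almost everywhere.

### 5.1. Gauges

A *gauge with defect $\varepsilon$* consists of a smooth closed real $(1,1)$-form $\beta$, functions $\varphi$ and $R\ge L$ on $X$, and fibrewise seminorms $N$ on $T^*X$, such that:

* **(G1)** $\varphi$, $\varphi-R$ and $\log N$ are $(\beta+\varepsilon\omega)$-psh;
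* **(G2)** $e^{-1.1R}|p|\le e^{-\varphi}N(p)\le e^{-0.9R}|p|$.

Put
$$B_x=\{\xi\in T_xX:|p(\xi)|\le e^{-\varphi(x)}N(x,p)\text{ for all }p\}.$$
This is a convex circled set lying between the balls of radii $e^{-1.1R(x)}$ and $e^{-0.9R(x)}$. In the chart $U_i$ define
$$u^*(x,t)=\sup_{\xi\in B_x}u(x+e^t\xi),\qquad S^i_\lambda u(x)=\inf_{t<0}\big(u^*(x,t)-\lambda t\big).$$
This is a version of the Kiselman–Demailly transform [Ki, De] with singular balls.

**Lemma 8.** *Fix $\lambda>0$. For large $L$ the following hold.*

(a) *If $u$ is psh near $\overline{U_i}$, then $S^i_\lambda u+\lambda\varphi$ is $\lambda(\beta+2\varepsilon\omega)$-psh. This also holds jointly in any further variables in which $u$ is jointly psh.*

(b) *On overlaps, $|S_\lambda^iu-S_\lambda^ju|\le\lambda\delta$.*

(c) *If $u\le C$ is psh and $u^*(x,0)\ge-aR(x)-C$, where $a<\lambda/2$ is fixed, then $S^i_\lambda u(x)=u^*(x,0)$.*

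*Proof.* (a) Write $\beta=dd^cb$. Put $\tilde N=Ne^{b+\varepsilon|z|^2}$ and $\tilde\varphi=\varphi+b+\varepsilon|z|^2$. Both are psh. Let $\tilde B_x=\{\xi:|p(\xi)|\le\tilde N(x,p)\ \forall p\}$. On the pseudoconvex domain $\{\operatorname{Re}\tau+\tilde\varphi(x)<0\}$ define
$$\Phi(x,\tau)=\sup_{\xi\in\tilde B_x}u(x+e^\tau\xi).$$
This function is upper semicontinuous. We show that it is psh by a duality argument, as in [Sł].

Take a small holomorphic disc $(x(\zeta),\tau(\zeta))$ and $\xi_0\in\tilde B_{x(0)}$. For every polynomial covector $p(\zeta)$,
$$|p(0)(\xi_0)|\le\tilde N(x(0),p(0))\le\int_{|\zeta|=1}\tilde N(x(\zeta),p(\zeta)),$$
where the circle has total measure one. By Hahn–Banach, the functional $p\mapsto p(0)(\xi_0)$ is represented by a bounded function $\xi(\zeta)$ on the circle, with $\xi(\zeta)\in\tilde B_{x(\zeta)}$ almost everywhere. Its negative Fourier coefficients vanish, so it extends holomorphically, with $\xi(0)=\xi_0$. Therefore
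$$u(x(0)+e^{\tau(0)}\xi_0)\le\int_{|\zeta|=1}u(x+e^\tau\xi)\le\int_{|\zeta|=1}\Phi(x,\tau).$$

So $\Phi$ is psh, and it is independent of $\operatorname{Im}\tau$. By Kiselman's minimum principle [Ki], the function $\inf_\tau(\Phi-\lambda\operatorname{Re}\tau)=S^i_\lambda u+\lambda\tilde\varphi$ is psh.

(b) For $t\le0$, a change of chart alters a displacement in $e^tB_x$ by $O(e^{2t}e^{-1.8R})$. This error lies in $Ce^{-0.7R}e^tB_x\subset\delta e^tB_x$. By convexity, $u^*(x,t)$ in one chart is at most $u^*(x,t+\delta)$ in the other. This gives (b).

(c) The function $u^*(x,t)$ is convex in $t$ and at most $C$ for $t\le R/2$. So its slope for $t\le0$ is at most $2a+C/R<\lambda$. ∎

Let $u$ be $\gamma$-psh on $X$, where $\gamma$ is a fixed closed form with local potentials $b_i$. Then $S^i_\lambda(u+b_i)-b_i=S_\lambda^iu+O(\delta)$. Add $\lambda\varphi$ to these functions and glue by (F3). We obtain a function $\hat u$ on $X$ such that
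$$\hat u=S^i_\lambda u+O(\delta),\qquad \hat u+\lambda\varphi\ \text{ is }\ \big(\gamma+\lambda\beta+(2\lambda\varepsilon+C\delta)\omega\big)\text{-psh}.\tag{4}$$

### 5.2. A gauge with small defect

Let $\eta$ be the curvature form with $\eta+dd^c\ell\ge0$. Proposition 7 gives a fixed $w_0\in\mathcal K$ with $\theta_{w_0}\ge c\mathbf 1_{\{w_0\ge\ell\}}\omega$. By (F2),
$$\eta+dd^c\max(w_0,\ell)\ge-C\mathbf 1_{\{w_0\ge\ell\}}\omega .$$
For a large constant $A$ put
$$\gamma=A\theta+\eta,\qquad u_1=Aw_0+\max(w_0,\ell),\qquad u_2=(A+1)w_0+\ell .$$
Then $u_1\le0$ is $\gamma$-psh, $u_2$ is $(\gamma+\theta)$-psh, and $u_2\le u_1+\ell$. Let $\ell'$ be the sum of $\ell$ and a weight of $\mathcal I(mu_2)$. None of these objects depends on $L$.

**Proposition 9.** *For large $L$ there is a gauge with defect at most $C\delta$ such that*
$$L+|\ell|\le R\le3(L+|\ell'|).\tag{5}$$

*Proof.* The choice $\beta=0$, $\varphi=0$, $R=L-\ell$, $N=e^{-R}|p|$ is a gauge with finite defect satisfying (5). It suffices to turn any gauge satisfying (5), with defect $\varepsilon$, into another one satisfying (5), with defect $\varepsilon/2+C\delta$. Finitely many repetitions then finish the proof.

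Take $\lambda=0.03$, and form $\hat\rho,\hat u_1,\hat u_2$ as in (4). Since $|\ell|\le R$ and $m=400n$, (F1) gives $\operatorname{ess\,sup}_{x+B_x}\psi\ge-0.01R$. Thus
$$-0.01R-C\le\hat\rho\le C .\tag{6}$$

Apply the same construction to $\log N_0(x,p)$, holding the covector $p$ constant in each chart. Lemma 8(c) applies with $a=0.01$. So the local regularizations are logarithms of suprema of seminorms, and these suprema are at least $ce^{-0.01R}|p|$.

Changing the chart changes $p$ by $O(e^{-0.9R}|p|)$ on $x+B_x$. This changes the logarithms by $O(\delta)$, so the gluing still works. We obtain norms $\hat N$ such that $\log\hat N$ has the plurisubharmonicity property in (4), with $\theta$ in place of $\gamma$, and
$$-0.01R-C\le\log(\hat N/|p|)\le C.\tag{7}$$

Since $e^{-0.9R}\le|s|$, we have $\ell\le\ell(x)+C$ on $x+B_x$. Combining this with (F1) for $u_2$, and using $\lambda\ge2n/m$, we get
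$$\hat u_2\le\hat u_1+\ell+C,\qquad\hat u_1\le C,\qquad\hat u_2\ge\ell'-0.01R-C.\tag{8}$$

Define
$$
\begin{aligned}
\beta'&=(\tfrac14+3\lambda)\beta+\gamma+2\theta, &\qquad \varphi'&=(\tfrac14+3\lambda)\varphi+\hat u_1+2\hat\rho,\\
R'&=L+\tfrac14R+\hat u_1-\hat u_2+\hat\rho, & N'&=e^{\varphi'-R'-\hat\rho}\hat N .
\end{aligned}
$$
Then
$$\varphi'-R'=-L+\tfrac14(\varphi-R)+(\hat u_2+\lambda\varphi)+(\hat\rho+\lambda\varphi)+\lambda\varphi .$$
The function $\log N'$ is the same expression with $\log\hat N$ in place of $\hat\rho$. By (4), condition (G1) holds with defect $(\frac14+6\lambda)\varepsilon+C\delta\le\varepsilon/2+C\delta$.

For large $L$, (6) and (8) give
$$L+|\ell|+R/5\le R'\le L+|\ell'|+0.26R+C .$$
So $R'$ satisfies (5). Finally, (6) and (7) give $|\log(\hat N/|p|)-\hat\rho|\le R/50\le R'/10$, which is (G2). ∎

### 5.3. The Kähler current

Use the gauge of Proposition 9. By Skoda's uniform integrability theorem there is $a\ge1$ such that
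$$\sup_{x+B_x}w\ge-aR(x)\qquad\text{for all }w\in\mathcal K.$$
Put $K=6a$. By Proposition 7 there is $w\in\mathcal K$ with
$$\theta_w\ge\kappa\,\mathbf 1_{\{w>K(\ell'-L)\}}\,\omega,\qquad\kappa=cL^{-n}\le1 .$$

In each chart put
$$w_i=\max\big(w,\ K(\ell'-L)+C_1(1+|z|^2)\big).$$
For a large fixed $C_1$, (F2) gives $\theta_{w_i}\ge\kappa\omega$ throughout the chart. Write $\theta=dd^cb_i$ and $q_i=b_i-\frac\kappa2|z|^2$. Then $w_i+q_i$ is psh.

Since $e^{\ell'/2}$ is Lipschitz, (5) shows that on $x+B_x$,
$$\ell'-L\le\max(\ell'(x),-1.8R(x))-L+C\le-R(x)/3+C .$$
So the second entry in $w_i$ is at most $-2aR(x)+C$ there. Hence $w_i$ and $w$ have the same supremum on $x+B_x$.

Take $\lambda=3a$. Lemma 8(c), applied to $w_i+q_i$ and to $w+b_i$, gives
$$f_i:=S_\lambda^i(w_i+q_i)-q_i+\lambda\varphi=S_\lambda^iw+\lambda\varphi+O(\delta).$$
By Lemma 8(b), the $f_i$ differ by $O(\delta)$ on overlaps. By Lemma 8(a),
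$$\theta+\lambda\beta+dd^cf_i\ge(\kappa/2-C\delta)\,\omega .$$
Gluing by (F3) produces a function $f$ on $X$ with
$$\theta+\lambda\beta+dd^cf\ge\big(\tfrac c2L^{-n}-Ce^{-L/2}\big)\,\omega .$$
For large $L$ this is a Kähler current, so $X\in\mathcal C$. This proves Theorems C and A. ∎

## 6. Proof of Theorem B

It suffices to treat a family over a disc $\Delta$. Indeed, in a coordinate ball that meets the Kähler locus, every point lies on a disc that meets it. The disc case then shows that the closure of the Kähler locus is open, and that all fibres over it are in $\mathcal C$.

Let $U\subset\Delta$ be the Kähler locus. It is open by Kodaira–Spencer. Identify the groups $H^2(X_t,\mathbb R)$ with one Euclidean space, with norm $|\cdot|$.

A family of real $(1,1)$-classes is *parallel* if its derivative lies in $H^{2,0}\oplus H^{0,2}$. For reasons of type, parallel transport preserves $\int_Z\alpha^{\dim Z}$ along families of cycles. We use two results of Demailly–Păun [DP, Thms. 0.1, 0.9 and §5].

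* **(DP1)** On a compact Kähler manifold, the Kähler cone is a connected component of the set of classes with $\int_Z\alpha^{\dim Z}>0$ for all subvarieties $Z$.
* **(DP2)** In a family of Kähler manifolds over a small ball, the following holds outside a countable union of proper analytic subsets, that is, at *very general* points. Each subvariety of the fibre is homologous to an effective cycle in every other fibre. Parallel transport identifies the Kähler cones of very general fibres.

### 6.1. The boundary of the Kähler locus

The next lemma is due to Liu–Shen [LS, Thm. 2]. We include a proof, based on their idea of deforming a Kähler modification.

**Lemma 10.** *The set $E=\{s\in\partial U:X_s\in\mathcal C\}$ is countable.*

*Proof.* A *tower* consists of a ball $B$, a holomorphic map $t:B\to\Delta$, and a finite sequence of blow-ups of $\mathcal X\times_\Delta B$ with centres smooth over $B$, whose final fibres are Kähler.

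Relative Douady spaces have countable topology [Fu]. Apply this successively to the centres, resolve the parameter spaces, and use openness of the Kähler condition. We obtain countably many towers that contain, as fibres, all sequences of smooth blow-ups of any $X_s$ ending in a Kähler manifold.

For each tower let $A_j\subset B$ be the exceptional sets in (DP2). Discard the countably many $s$ for which, in some tower, a component of $t^{-1}(s)$ equals $B$ or lies in some $A_j$. Suppose that some $s\in E$ remains.

Let $Z\subset X_s$ be irreducible of dimension $p>0$. Choose a sequence of blow-ups of $X_s$ ending in a Kähler manifold. If $Z\ne X_s$, arrange that one centre is a resolution of $Z$. This sequence is the fibre of a tower at some $b_0$. Choose very general $b,b'$ near $b_0$ with $t(b)=s$ and $t(b')\in U$.

Pull back a Kähler class of $X_{t(b')}$ and transport it to $b$. The result is nef by (DP2). It is the pullback of a class $\alpha$ on $X_s$, which is nef by [Pă]. The deformed centre still maps generically finitely to its image in $X_{t(b')}$, so $\int_Z\alpha^p>0$.

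Hence a class in the relative interior of the nef cone of $X_s$ has positive degree on every $Z$. It is nef and big, and its null locus is empty. The null locus of a nef and big class equals its non-Kähler locus [CT, Thm. 1.1], so this class is Kähler. This contradicts $s\notin U$. ∎

### 6.2. A mass functional

Fix a point of $\overline U$, call it $0$, and work on a small disc $W$ around it. Choose a smooth trivialization $X_0\times W$ whose discs $\{x\}\times W$ are holomorphic [Vo, Prop. 9.5]. The Hodge filtrations $F_t^p$ on forms then vary holomorphically. Fix a Gauduchon metric $\omega$ on $X_0$, and let $\omega_t$ be its $(1,1)$-part on $X_t$. All constants below are uniform on $W$.

**Lemma 11.** *There are $(2n-2)$-forms $\Psi_t$, of any prescribed finite regularity and holomorphic in $t\in W$, such that $d\Psi_t$ has type $(n,n-1)$ on $X_t$ and $\operatorname{Re}\Psi_0=\omega^{n-1}$.*

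*Proof.* Let $V_t$ be the space of closed holomorphic $1$-forms on $X_t$. By the maximum principle, $V_t\oplus\overline{V_t}$ injects into $H^1(X_t,\mathbb C)$. So $\dim V_t\le b_1/2$, with equality on $U$. The space $V_t$ is the kernel of $d$ on $(1,0)$-forms, which is a holomorphic family of operators with injective symbol. The locus of equality is therefore analytic, and so it is all of $W$.

The transposed operators $P_t\Psi=d\Psi\bmod F^n_t$ thus have closed range and cokernels of constant finite dimension. Their kernels in a Sobolev space form a holomorphic bundle, so it suffices to find $\Psi_0$.

The real form $-i(\partial-\bar\partial)\omega^{n-1}$ is closed, and pairs to zero with $V_0\oplus\overline{V_0}=H^1$. So it equals $d\Phi$ for a real form $\Phi$. Take $\Psi_0=\omega^{n-1}+i\Phi$. Then $d\Psi_0=2\partial\omega^{n-1}$. ∎

For a closed real $(1,1)$-form $\alpha$ on $X_t$, put
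$$\mu_t(\alpha)=\operatorname{Re}\int\alpha\wedge\Psi_t .$$
This depends only on the Bott–Chern class, since $\partial u\wedge d\Psi_t=0$. On positive forms it is uniformly comparable to the mass.

Every class $\alpha$ has a unique representative $\theta^\alpha$ of constant $\omega_t$-trace. For Kähler classes,
$$|\alpha|+\|\theta^\alpha\|_{C^k}\le C_k\,\mu_t(\alpha).\tag{9}$$
Indeed, $\theta^\alpha$ differs from a Kähler form by $dd^c\phi$, where the Laplacian of $\phi$ has $L^1$ norm $O(\mu_t(\alpha))$. So $\theta^\alpha$ is $O(\mu_t(\alpha))$ as a distribution. It lies in the kernel of $D_t\theta=(d\theta,\,d\operatorname{tr}_{\omega_t}\theta)$, which has injective symbol. Elliptic estimates give (9).

**Lemma 12.** *Suppose $t_j\to s\in W$, and $X_{t_j}$ has a Kähler class $\alpha_j$ with $\alpha_j^n=1$ and $\mu_{t_j}(\alpha_j)$ bounded. Then $X_s$ has* (V)*.*

*Proof.* By (9), a subsequence of $\theta^{\alpha_j}$ converges smoothly to some $\theta$. For every smooth $\phi$, Lemma 3 gives
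$$\int(\theta_\phi)^n_+=\lim_j\int(\theta^{\alpha_j}+dd^c_{t_j}\phi)^n_+\ge1.\qquad∎$$

### 6.3. The differential inequality

Let $\mathcal N$ be the closure of the set of Kähler classes in $(U\cap W)\times H^2(X_0,\mathbb R)$. Define
$$g(t)=\min\{\mu_t(\alpha):\alpha\in\mathcal N_t,\ \alpha^n=1\}.$$
Estimate (9) extends to $\mathcal N$. So the minimum is attained, and $g$ is positive and lower semicontinuous on $U\cap W$.

For $\alpha\in\mathcal N_t$ with $\alpha^n=1$, and any holomorphic $2$-form $\sigma$ on $X_t$, we have
$$\|\sigma\|_\infty^2\le C\,\mu_t(\alpha)^2\int\alpha^{n-2}\sigma\bar\sigma.\tag{10}$$
To prove this, we may assume by continuity that $\alpha$ is Kähler. By Yau's theorem, represent it by a metric whose volume form $dV$ is proportional to $\omega_t^n$. Pointwise, $|\sigma|_{\omega_t}\le C(\operatorname{tr}_{\omega_t}\alpha)|\sigma|_\alpha$. Hölder's inequality gives
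$$\int|\sigma|_{\omega_t}^{2/3}\,dV\le C\mu_t(\alpha)^{2/3}\Big(\int|\sigma|_\alpha^2\,dV\Big)^{1/3}.$$
The mean value inequality for holomorphic functions now gives (10).

**Proposition 13.** *On $U\cap W$, the function $g$ is a supersolution of $\partial_t\partial_{\bar t}g\le Cg$.*

*Proof.* Let $W'\subset U\cap W$ be a small disc. For $t,t_1\in W'$, the projection $H^{1,1}_t\to H^{1,1}_{t_1}$ is an isomorphism that takes some Kähler class to a Kähler class. For real $\alpha\in H^{1,1}_{t_1}$, write its inverse image as
$$\alpha(t)=\alpha+\zeta(t)+\overline{\zeta(t)},\qquad\zeta(t)\in H^{2,0}_{t_1}.$$

*Step 1: if $\alpha\in\mathcal N_{t_1}$, then $\alpha(t)\in\mathcal N_t$.* By continuity in $(t_1,\alpha,t)$, we may assume that $\alpha$ is Kähler and $t$ is very general. A $p$-dimensional subvariety $Z\subset X_t$ is homologous to an effective cycle $Z_1$ in $X_{t_1}$. The terms $\int_{Z_1}\alpha^{p-2k}\zeta^k\bar\zeta^k$ are nonnegative, so
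$$\int_Z\alpha(t)^p\ge\int_{Z_1}\alpha^p>0 .$$
The inverse image of the Kähler cone of $X_{t_1}$ is connected and meets the Kähler cone of $X_t$. By (DP1) it lies in that cone.

*Step 2: derivatives at $t_1$.* All derivatives of $\alpha(t)$ lie in $H^{2,0}_{t_1}\oplus H^{0,2}_{t_1}$. Since $F^1H^2$ is a holomorphic subbundle, $\partial_{\bar t}\alpha(t)\in F^1_tH^2$. Hence $\sigma:=\partial_{\bar t}\alpha(t_1)$ lies in $H^{2,0}_{t_1}$.

By Griffiths transversality, $\partial_t\partial_{\bar t}\alpha(t_1)\in F^1_{t_1}H^2$. This class is real and has no $(1,1)$-part, so it is zero. Thus $\alpha(t)^n$ has zero gradient at $t_1$, and there
$$\partial_t\partial_{\bar t}\,\alpha(t)^n=n(n-1)Q,\qquad Q=\int\alpha^{n-2}\sigma\bar\sigma .$$

*Step 3: the mass.* Over $W'$ the $\partial\bar\partial$-lemma holds and the Hodge numbers are constant. So $d\Psi_t=d\Xi_t$ for a holomorphic family of $(n,n-2)$-forms $\Xi_t$. The class $\Lambda(t)=[\Psi_t-\Xi_t]$ is holomorphic in $t$, and $\mu_t(\alpha(t))=\operatorname{Re}\Lambda(t)\cdot\alpha(t)$.

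Since $\partial_t\Xi_t\in F_t^{n-1}$, its product with $\sigma$ vanishes at $t_1$. Therefore, at $t_1$,
$$\partial_t\partial_{\bar t}\,\mu_t(\alpha(t))=\operatorname{Re}\int\partial_t\Psi_t\wedge\sigma\le C\|\sigma\|_\infty .$$
This constant does not involve $\Xi_t$, so it is uniform on $W$.

*Step 4.* Let $\alpha$ attain $g(t_1)$. By Step 1, the smooth function $f(t)=\mu_t(\alpha(t))/(\alpha(t)^n)^{1/n}$ touches $g$ from above at $t_1$. By Steps 2 and 3 and (10),
$$\partial_t\partial_{\bar t}f(t_1)\le g(t_1)\big(C\sqrt Q-(n-1)Q\big)\le C'g(t_1).$$
So $g$ is a viscosity supersolution. For this linear operator, that is the same as a supersolution in the sense of potential theory. ∎

### 6.4. The non-Kähler locus is polar

The family $\hat X_t$ has the same Kähler locus $U$. Let $\hat g$ be the corresponding function. By Lemma 12 and Theorem C, $g+\hat g$ tends to $+\infty$ at every point of $(\partial U\cap W)\setminus E$.

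By Lemma 10 there is a positive superharmonic function $h\not\equiv\infty$ on $W$ that equals $+\infty$ on $E\cap W$. Put
$$G=g+\hat g+h\ \text{ on }U\cap W,\qquad G=+\infty\ \text{ on }W\setminus U .$$
Then $G$ is lower semicontinuous.

Let $k$ be a positive solution of $\partial_t\partial_{\bar t}k=Ck$. Each $\min(G,jk)$ is a supersolution on all of $W$, because it equals $jk$ near $W\setminus U$. Their increasing limit $G$ is not identically infinite, so it is a locally integrable supersolution. In particular its Laplacian is a measure, and $G$ is locally a superharmonic function plus a continuous one. We conclude that
$$W\setminus U\text{ is polar},\qquad g,\hat g\in L^p_{\rm loc}(W)\ \text{ for all }p<\infty.\tag{11}$$
Thus $\overline U$ is open, and so $\overline U=\Delta$.

### 6.5. Bounded mass along a ray

It remains to show that $X_0\in\mathcal C$. By (11), for almost every ray from $0$, a short segment with $0$ removed consists of very general points of $U$, and $\int_0 g^n\,dr<\infty$ along it. Rotate so that this ray is $t=r>0$.

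The operators $D_r$, and $\bar\partial$ on $(2,0)$-forms, have injective symbol and depend real-analytically on $r$. By finite-dimensional reduction and the Smith normal form, their kernels for small $r>0$ have frames that are analytic at $r=0$ and linearly independent there. We thus have analytic families of forms that give bases of $H^{1,1}_r$ and $H^{2,0}_r$ for $r>0$. By Cramer's rule, the Hodge projection $\Pi(r)$ and the Euclidean projection $\Pi^\perp(r)$ onto $H^{1,1}_r$ are meromorphic at $r=0$.

We claim that every parallel family $c(r)$ satisfies
$$|\dot c|\le Cg^n|c| .\tag{12}$$
Fix $r$, write $\dot c=\sigma+\bar\sigma$, and let $\alpha$ attain $g(r)$. Extend $\alpha$ and $\sigma$ with constant coefficients in the frames. By (9), $|\alpha|+|\dot\alpha|\le Cg$. Also $|\dot\sigma|\le C\|\sigma\|_\infty$. Differentiating the identity $\int\alpha^{n-2}\sigma\,c=0$ gives
$$\int\alpha^{n-2}\sigma\bar\sigma\le Cg^{n-2}\|\sigma\|_\infty|c| .$$
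Together with (10), this proves (12).

Parallel families solve $\dot c=Mc$, where $M=\dot\Pi\,\Pi^\perp$. By (12), $\|M\|\le Cg^n$, which is integrable. A meromorphic function that is integrable at $r=0$ has no pole there. So $M$ is analytic at $0$, and hence so is every parallel family.

Now let $c(r)$ be the parallel transport of a Kähler class of volume one. By (DP2) it is Kähler of volume one for all small $r>0$.

For Kähler classes $\alpha,c$ with $\alpha^n=1$, the Morse inequality [Po1, To] shows that $n(\alpha^{n-1}\cdot c)\,\alpha-c$ is pseudoeffective. Hence
$$\mu_t(c)\le n(\alpha^{n-1}\cdot c)\,\mu_t(\alpha).$$
By continuity this also holds for $\alpha\in\mathcal N_t$. Taking $\alpha$ to attain $g(r)$ gives $\mu_r(c(r))\le Cg(r)^n$.

The coefficients of $c(r)$ in the frame of $\ker D_r$ are meromorphic at $0$. By (9) they are $O(g^n)$, hence integrable, hence bounded. So $\mu_r(c(r))$ is bounded, and $X_0$ has (V) by Lemma 12.

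The same argument shows that $\hat X_0$ has (V). By Theorem C, $X_0\in\mathcal C$. Since $0$ was an arbitrary point of $\overline U=\Delta$, every fibre is in $\mathcal C$. Finally $\Delta\setminus U=E$, which is countable by Lemma 10. This proves Theorem B. ∎
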